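# The Ruelle zeta function at zero is arbitrary for contact Anosov flows in dimension at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in dimension at least 5, every Anosov contact form has smooth, $C^2$-small conformal perturbations whose Ruelle zeta function has any prescribed finite real Laurent expansion at zero. Thus every integer occurs as the order of vanishing, whereas in dimension 3 this order is fixed by the topology. The result extends to irreducible unitary twists of real or complex type. For acyclic twists it produces zeros and poles of all orders where Fried's formula predicts the Reidemeister torsion. The proof modifies the form along exponentially many long orbit segments, in such a way that the effect on the transfer operator is asymptotically of finite rank.

Let $M$ be a compact connected manifold of dimension $2n+1$. We call a smooth contact form $\alpha$ on $M$ *Anosov* if its Reeb flow is Anosov, with orientable stable and unstable bundles. Given a unitary representation $\rho$ of $\pi_1(M)$, the Ruelle zeta function is the following product over the primitive closed orbits $\gamma$, with periods $T_\gamma$:
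$$
\zeta_{\alpha,\rho}(s)=\prod_\gamma\det\big(I-\rho(\gamma)e^{-sT_\gamma}\big),\qquad \operatorname{Re}s\gg1 .
$$
It extends meromorphically to $\mathbb C$ [GLP13, DZ16].

For $n=1$ and trivial $\rho$, its order at $s=0$ is always $b_1(M)-2$, by Dyatlov–Zworski [DZ17]. For $n=2$, Cekić–Delarue–Dyatlov–Paternain [CDDP22] found that the order can jump. We ask which restrictions on the Laurent expansion at zero survive for $n\geq2$.

Let $h$ and $\lambda$ be the entropy and the largest Lyapunov exponent of the Liouville measure. By Pesin's formula $h$ is the sum of the $n$ positive exponents, so $\lambda<h$ when $n\ge2$.

**Theorem 1.** *Let $\alpha$ be an Anosov contact form on $M$, with $n\geq2$. Let $\rho$ be an irreducible unitary representation which is either the complexification of a real one (then put $\mathbb K=\mathbb R$) or not isomorphic to $\bar\rho$ (then put $\mathbb K=\mathbb C$). Fix an integer $r\ge2$, for instance $r=2$, such that*
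$$r\lambda<2h.\tag{1.1}$$
*Then for all $F\in\mathbb K[s,s^{-1}]$, $L\in\mathbb N$ and $\varepsilon>0$ there exists $f\in C^\infty(M;\mathbb R)$ such that $\|f-1\|_{C^r}<\varepsilon$, the form $f\alpha$ is Anosov, and*
$$\zeta_{f\alpha,\rho}(s)=F(s)+O(s^L)\quad\text{as }s\to0 .$$
*If $M$ is real analytic, then $f$ can be chosen real analytic.*

The theorem covers all unitary characters. It has the following consequences.

1. For each $m\in\mathbb Z$, the forms whose untwisted zeta function has order exactly $m$ at zero are $C^2$-dense among Anosov contact forms. So topology bounds this order neither from above nor from below.
2. For acyclic $\rho$, Fried [Fri87, p. 66] raised the possibility that $|\zeta_{\alpha,\rho}(0)|^{(-1)^n}$ equals the Reidemeister torsion for every real analytic contact flow. For each acyclic $\rho$ as in Theorem 1, this fails arbitrarily $C^2$-close to every analytic Anosov contact form. Any value in $\mathbb K$ occurs, as do zeros and poles of any order.
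3. Let $(\Sigma,g)$ be a compact oriented negatively curved manifold of dimension $n+1\ge3$. A $C^2$-small conformal change of its contact form keeps the unit cospheres strictly convex. Hence the above behavior occurs for geodesic flows of (possibly irreversible) Finsler metrics $C^2$-close to $g$. If $g$ is hyperbolic, they can be taken $C^{2n-1}$-close.

### 1.1. Outline of the proof

We write $\zeta_{\alpha,\rho}=Z/Y$, where $Y$ is entire and $Z$ has at most a pole of bounded order at zero.

The return map to a small transversal has nearly $e^{hT}$ branches of length about $T$ which all start very close to one stable disc and end very close to one unstable disc. We change $\alpha$ by about $e^{-hT}$ in the middle of each branch. The branch has width at least about $e^{-\lambda T/2}$ there, so the change is $C^r$-small under (1.1). This step is impossible for $n=1$.

As $T\to\infty$, the contributions of the branches add up to a finite rank operator multiplied by a function $\mu(s)$, whose Taylor polynomial we can prescribe. The effect on $Y$ and $Z$ is asymptotically
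$$
Y\mapsto Y(1-\mu G_1),\qquad Z\mapsto Z(1-\mu G_1+s\mu G_0),\tag{1.2}
$$
where $G_0,G_1$ are matrix elements of the unperturbed resolvent. This is Theorem 2 below.

To obtain exact Laurent coefficients from (1.2), we start from a form minimizing the order of $Z-FY$ at zero. We then use a nonvanishing property of $G_0,G_1$ and Brouwer's fixed point theorem.

### 1.2. A question

Our perturbations are localized in phase space, and we do not obtain Riemannian metrics. Does every integer occur as the order at zero for negatively curved Riemannian metrics on a fixed manifold of dimension at least 3?

### 1.3. Previous work

Fried [Fri86] computed the order and the value at zero for hyperbolic manifolds, and Shen [She18] proved the torsion formula for locally symmetric spaces. In variable curvature the closest results are these:

- Dang–Guillarmou–Rivière–Shen [DGRS20] showed that the value at zero is locally constant as long as zero is not a resonance. They deduced Fried's formula in a $C^\infty$ neighborhood of the geodesic flow of a hyperbolic 3-manifold. By Theorem 1, no $C^3$ neighborhood of the contact form has this property.
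- Cekić–Paternain [CP20] found jumps of the order for volume preserving flows in dimension 3.
- In [CDDP22] the order changes from $4-2b_1$ to $4-b_1$ under generic conformal perturbations of a hyperbolic 3-manifold, and a formula is conjectured for generic contact forms. Humbert–Tao [HT26] extended the value $4-b_1$ to generic metrics in the same component of Anosov metrics. Theorem 1 says nothing about $C^\infty$-generic forms.
- Becker–Lawton [BL26] disproved Fried's formula for a sequence of nearly hyperbolic Riemannian metrics and nearly trivial characters on a 3-manifold. Their zeta functions are holomorphic at zero, and they leave open whether these vanish there.
- Chaubet–Dang [CD24] corrected the leading coefficient by a finite dimensional torsion and obtained a deformation invariant. Theorem 1 shows that a correction is unavoidable in every dimension at least 5.

Jézéquel [Jez20] realized many entire functions as dynamical determinants by choosing weights on a horseshoe. We have no weight to choose, and we perturb the flow itself. Our proof borrows horseshoe approximation from Katok [Kat80], pinning coordinates from Rugh [Rug92], and the splitting into triangular and trace class operators from Baladi–Tsujii [BT08].

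### 1.4. Structure of the paper

- §2 recalls the resolvent and defines $Y$ and $Z$.
- §3 constructs the homoclinic orbits that guide the branches.
- §4 studies the finite rank model and deduces Theorem 1 from Theorem 2.
- §5 constructs the perturbations and proves Theorem 2.

## 2. Contact Anosov flows

This section collects the analytic background. Let $X$ be the Reeb field, $\varphi_t$ its flow, and $\theta>0$ a uniform rate of contraction and expansion on $E_s,E_u$. Let $E_u^*$ and $E_s^*$ be the annihilators of $\mathbb RX\oplus E_u$ and $\mathbb RX\oplus E_s$. Differential forms take values in the flat Hermitian bundle with holonomy $\rho$.

### 2.1. The resolvent

On $k$-forms annihilated by $\iota_X$, put $R(s)=\int_0^\infty e^{-st}\varphi_{-t}^*\,dt$. We use two facts from [FS11] and [DZ16, §3].

**(R1)** For large $m$, the operator $R(s)$ is meromorphic in $\operatorname{Re}s>-1$ on a Sobolev space $\mathcal H^m$ of variable order in $[-m,m]$. The order is $-m$ on a conic neighborhood of $E_u^*$ and $m$ on a conic neighborhood of $E_s^*$. These neighborhoods do not depend on $m$.

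**(R2)** The kernel of $R(s)$ is meromorphic with values in the distributions whose $\mathrm{WF}'$ lies in the union of the diagonal, $E_u^*\times E_s^*$, and
$$\{(\varphi_t(x),d\varphi_t(x)^{-T}\eta,x,\eta): t\ge0,\ \eta(X)=0\}.$$

### 2.2. Zeta functions

For a closed orbit $\gamma$ with primitive period $T^\sharp_\gamma$, let $\mathcal P_\gamma=d\varphi_{-T_\gamma}|_{E_u\oplus E_s}$. The functions
$$
\zeta_k(s)=\exp\Big(-\sum_\gamma\frac{T_\gamma^\sharp\,\operatorname{tr}\rho(\gamma)\,\operatorname{tr}(\wedge^k\mathcal P_\gamma)\,e^{-sT_\gamma}}{T_\gamma\,|\det(I-\mathcal P_\gamma)|}\Big),\qquad 0\le k\le 2n,
$$
are entire. The order $m_k(s_0)$ of $\zeta_k$ at $s_0$ is the dimension of the space $C_0^k$ of generalized resonant $k$-forms at $s_0$ annihilated by $\iota_X$ [DZ16, §4]. Moreover $\zeta_{\alpha,\rho}=Z/Y$, where
$$
Y=Y_\alpha=\prod_{\substack{k-n\text{ odd}\\k\ne n-1}}\zeta_k,\qquad Z=Z_\alpha=\frac1{\zeta_{n-1}}\prod_{k-n\text{ even}}\zeta_k .
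$$

**Lemma 2.1.** *Let $\beta=\sum_j\dim H^j(M;\rho)$. Then $s^\beta Z$ is entire.*

*Proof.* Fix $s_0$. The spaces $C^k=C_0^k\oplus(\alpha\wedge C_0^{k-1})$ form a complex under $d$. It is exact if $s_0\neq0$, by Cartan's formula. If $s_0=0$, its cohomology is $H^\bullet(M;\rho)$, by [DR20, Theorem 2.1]. We have
$$
m_n(s_0)=\sum_{j\le n}(-1)^{n-j}\dim C^j=\operatorname{rank}(d|_{C^n})+\sum_{j\le n}(-1)^{n-j}\dim H^j(C^\bullet).
$$
If $u\in C_0^{n-1}$ and $d(\alpha\wedge u)=0$, then $\alpha\wedge d\alpha\wedge u=0$, so $u=0$. Hence the rank is at least $m_{n-1}(s_0)$, and $s^\beta\zeta_n/\zeta_{n-1}$ is entire. ∎

The entire functions $\zeta_k$ depend continuously on $\alpha\in C^\infty$. This follows from Vitali's theorem and the uniform resolvent bounds of [DGRS20, §6], which control $\partial_s\log\zeta_k$ away from resonances. By Lemma 2.1 and Cauchy's formula, the Laurent coefficients of $Y_\alpha$ and $Z_\alpha$ at zero are continuous in $\alpha$ as well.

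## 3. Homoclinic orbits

In this section we find many homoclinic orbits with controlled expansion. We also find finitely many further ones, which will be used to adjust lengths and holonomies. Throughout, $\alpha$ satisfies (1.1).

Let $\gamma_0:\mathbb R\to M$ be a closed orbit of period $\tau_0$. An *excursion* is a parametrized orbit $v$, together with a number $t_v$, such that
$$
d\big(v(-t),\gamma_0(-t)\big)+d\big(v(t_v+t),\gamma_0(t)\big)\le Ce^{-\theta t},\qquad t\ge0.\tag{3.1}
$$
Every orbit homoclinic to $\gamma_0$ can be made into an excursion, and multiples of $\tau_0$ may be added to $t_v$.

### 3.1. A horseshoe

**Lemma 3.1.** *There exist $h_1,\lambda_1>0$ with $r\lambda_1<2h_1$, a compact invariant set $\Lambda\ne M$, and a closed orbit $\gamma_0\subset\Lambda$ such that:*

1. *$\|d\varphi_t\|\le Ce^{\lambda_1|t|}$ along all orbit segments in a neighborhood of $\Lambda$.*
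2. *For large $T$, at least $e^{h_1T}$ distinct orbits in $\Lambda$ are excursions $w$ with $0\le t_w\le T$ and with a uniform constant in (3.1).*

*Proof.* Fix a small $\kappa>0$. Choose $t_0$ so that the Lipschitz function $\phi=t_0^{-1}\log\|d\varphi_{t_0}\|$ has Liouville average less than $\lambda+\kappa$. By subadditivity,
$$\log\|d\varphi_t(x)\|\le C+\int_0^t\phi(\varphi_u(x))\,du,\qquad t\ge0 .$$
Also $\|d\varphi_t^{-1}\|\le C\|d\varphi_t\|$, since $d\varphi_t$ is symplectic on $\ker\alpha$.

By [Bow73], the flow is a bounded-to-one Hölder factor of a suspension of a mixing subshift of finite type. Lift the Liouville measure to an ergodic measure, and apply the theorems of Shannon–McMillan–Breiman, Abramov and Birkhoff. For arbitrarily large $\ell$ we get at least $e^{(h-\kappa)\ell}$ words of equal length with two properties:

- the flight time along the word lies in $[(1-\kappa)\ell,(1+\kappa)\ell]$;
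- the integral of $\phi$ along the word is at most $(\lambda+2\kappa)\ell$.

By Hölder continuity we can require these on whole cylinders. Adding boundedly many symbols, we can also require that the words concatenate freely.

Keep $\lceil e^{(h-\sqrt\kappa)\ell}\rceil$ of the words, and let $\Lambda$ consist of the orbits coded by their concatenations. Its entropy is less than $h$, so $\Lambda\neq M$. Let $\gamma_0$ be coded by the repetition of one word $a$. The sequences $\dots aa\,a_1\dots a_j\,aa\dots$ code excursions, each orbit arising $O(j)$ times.

This proves both statements, with $(h_1,\lambda_1)\to(h,\lambda)$ as $\kappa\to0$. The derivative bound passes from $\Lambda$ to a neighborhood after a slight increase of $\lambda_1$. ∎

### 3.2. Holonomies

An excursion $v$ defines a loop at $\gamma_0(0)$ as follows. For large $t$, follow $\gamma_0$ from time $0$ back to $-t$, then $v$ from $-t$ to $t_v+t$, then $\gamma_0$ from $t$ back to $0$. Let $\rho_v$ be the holonomy of this loop, and $\rho_0$ that of $\gamma_0$. Replacing $t_v$ by $t_v+\tau_0$ replaces $\rho_v$ by $\rho_0\rho_v$.

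Let $\mathcal R$ be the real span of $\rho(\pi_1(M))$. By our assumption on $\rho$ and the double commutant theorem, $\mathcal R$ is the full matrix algebra over $\mathbb K$.

**Lemma 3.2.** *There is a finite set $\mathcal V_0$ of homoclinic orbits with the following property. For each $J\in\mathbb N$ there is a set $\mathcal V$ of excursions along these orbits such that the elements $e^{-st_v}\rho_v$, $v\in\mathcal V$, form a real basis of $\mathcal R[s]/(s^J)$.*

*Proof.* 1. We first show that the loops of excursions generate $\pi_1(M)$; compare [Ada87]. Call two lifts of $\gamma_0$ to the universal cover *linked* if the weak unstable manifold of one meets the weak stable manifold of the other.

Both families of manifolds are dense. By local product structure, all lifts whose stable or unstable manifold meets a given small ball are joined by chains of links. By connectedness, any two lifts are so joined. Each link is an excursion, which proves the claim.

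2. Given excursions $v,v'$ and large $j$, shadowing yields an excursion with holonomy $\rho_{v'}\rho_0^j\rho_v$. Since $\rho_0^j\to I$ along a subsequence, the real span of all the $\rho_v$ is an algebra. It contains $I$ and the inverses $\rho_v^{-1}$, so it equals $\mathcal R$ by step 1. Choose finitely many excursions whose holonomies span $\mathcal R$, and let $\mathcal V_0$ be the set of their orbits.

3. The element $x=e^{-s\tau_0}\rho_0$ of $\mathcal R[s]/(s^J)$ has unipotent part $e^{-s\tau_0}$. Hence $e^{-s\tau_0}$, and therefore $s$, is a real polynomial in $x$. Thus the elements $x^je^{-st_v}\rho_v$, with $j\geq0$ and $v$ as in step 2, span $\mathcal R[s]/(s^J)$. They come from excursions along the same orbits. ∎

## 4. The finite rank model

In this section we restrict the resolvent to a transversal, compute the right-hand side of (1.2), and prove Theorem 1 assuming Theorem 2.

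### 4.1. The resolvent on a transversal

Homoclinic points of $\gamma_0$ are dense. Fix one, $z$, outside the closed set $\Lambda'=\Lambda\cup\bigcup\mathcal V_0$.

The local weak stable and unstable manifolds of $z$ cut any transversal through $z$ in transverse Lagrangians. Straighten them by Darboux coordinates, and then slide the transversal along the flow. We obtain a transversal $N$ with coordinates $(q,p)\in\mathbb R^{2n}$ centered at $z$, such that
$$
\alpha|_N=p\cdot dq,\qquad W^s=\{q=0\},\qquad W^u=\{p=0\}.
$$
Since $\alpha$ vanishes on $W^s$ and $W^u$, these are the local strong stable and unstable manifolds of $z$.

We take $N$ and $t_0>0$ so small that the closed flow box $\bigcup_{|t|\le t_0}\varphi_t(\overline N)$ misses $\Lambda'$ and meets the orbit of $z$ in a single segment. We identify the fibers of the flat bundle over this box with the fiber at $\gamma_0(0)$, using a fixed path.

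Let $\mathcal P$, $\tau$ and $\varrho$ be the partially defined first return map to $N$, its return time and its holonomy. On $k$-forms on $N$ put
$$\mathcal Tu=(\mathcal P^{-1})^*(e^{-s\tau}\varrho\,u).$$
We have $\mathcal P^*(p\cdot dq)=p\cdot dq+d\tau$. Therefore each smooth branch of $\mathcal T$ commutes with
$$
d_s=d+s\,(p\cdot dq)\wedge\qquad\text{and}\qquad\Omega\wedge,\quad\text{where }\Omega=\textstyle\sum_j dp_j\wedge dq_j .
$$
Note that $d_s^2=s\,\Omega\wedge$.

Fix $\chi\in C_c^\infty(N)$ equal to 1 near $z$, and define
$$
\mathcal G(s)=\chi\sum_{j\ge0}\mathcal T^j\chi=\chi I_+R(s)I_-\chi,\qquad\operatorname{Re}s\gg1.\tag{4.1}
$$
Here, in flow box coordinates,
$$I_-u=\chi_-(t)e^{-st}u,\qquad I_+u=\int\chi_+(t)e^{st}u(t,\cdot)\,dt,$$
where the cutoffs $\chi_\pm$ have integral 1 and are supported in $\{0<\pm t<t_0\}$.

Regard $N$ as a small subset of a torus, with Fourier variables $\xi=(\xi_q,\xi_p)\in\mathbb Z^{2n}$. For small $\vartheta>0$, consider the cones around $E_s^*$ and $E_u^*$,
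$$
\mathcal C_s=\{|\xi_p|\le\vartheta|\xi_q|\},\qquad\mathcal C_u=\{|\xi_q|\le\vartheta|\xi_p|\}.
$$
Let $[\xi]$ be the largest power of 2 not exceeding $\langle\xi\rangle$, and put
$$
g_{\rm in}(\xi)=\begin{cases}[\xi],&\xi\in\mathcal C_s,\\ [\xi]^{-1},&\xi\notin\mathcal C_s,\end{cases}\qquad
g_{\rm out}(\eta)=\begin{cases}[\eta]^{-1},&\eta\in\mathcal C_u,\\ [\eta],&\eta\notin\mathcal C_u.\end{cases}
$$
These weights satisfy
$$
g_{\rm in}(\xi)^{-1}\le C\langle\xi_p\rangle^2\langle\xi\rangle^{-1},\qquad g_{\rm out}(\eta)\le C\langle\eta_q\rangle^2\langle\eta\rangle^{-1}.\tag{4.2}
$$
Let $\mathcal H_{\rm in}$ and $\mathcal H_{\rm out}$ be the spaces of forms with norms $\|g_{\rm in}^m\hat u\|_{\ell^2}$ and $\|g_{\rm out}^m\hat u\|_{\ell^2}$. By the *entries* of an operator we mean its matrix entries in the Fourier basis.

**Lemma 4.1.** *Take $\vartheta$ small, then the flow box small, and then $m$ large. Then $\mathcal G(s):\mathcal H_{\rm out}\to\mathcal H_{\rm in}$ is meromorphic in $\operatorname{Re}s>-1$. Moreover $\mathcal G=\mathcal G'+\mathcal G''$, where $\mathcal G''$ is a meromorphic family of trace class operators, and the entry of $\mathcal G'$ from $\eta$ to $\xi$ vanishes unless $g_{\rm in}(\xi)\le C_0\,g_{\rm out}(\eta)$, for a constant $C_0$.*

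*Proof.* An element of $\mathcal H_{\rm out}$ is the sum of an $H^m$ form and an $H^{-m}$ form with Fourier support in $\mathcal C_u$. So $I_-\chi:\mathcal H_{\rm out}\to\mathcal H^m$ is bounded. Dually, $\chi I_+:\mathcal H^m\to\mathcal H_{\rm in}$ is bounded. The first statement now follows from (R1).

By (R2), the output and input covectors $\xi,\eta$ of any point of $\mathrm{WF}'(\mathcal G)$ satisfy
$$|\xi^s|\le C|\eta^s|,\qquad|\eta^u|\le C|\xi^u|,$$
where superscripts denote components in $E_s^*$ and $E_u^*$. For small $\vartheta$ and $c>0$, no nonzero such pair lies in the closed cone
$$
(\mathcal C_s\times\mathcal C_u)\ \cup\ \{\xi\in\mathcal C_s,\ |\eta|\le c|\xi|\}\ \cup\ \{\eta\in\mathcal C_u,\ |\xi|\le c|\eta|\}.
$$
Hence the entries of $\mathcal G$ decay rapidly on this cone. For large $C_0$, the cone contains all pairs with $g_{\rm in}(\xi)>C_0g_{\rm out}(\eta)$. Let $\mathcal G''$ consist of the entries at those pairs. ∎

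### 4.2. The model operator

Let $U\subset\mathbb R^n$ be a ball centered at 0, with $\chi=1$ near $\overline U\times\overline U$. Take real $A,B\in C_c^\infty(U)$ and put
$$H(p,Q)=B(p)A(Q).$$
Fix $\chi_1\in C_c^\infty(U\times U)$ equal to 1 near $\operatorname{supp}H$. We orient $N$ by $dp_1\cdots dp_n\,dq_1\cdots dq_n$, and $U\times U$ in the same way.

For a small real function $S(p,Q)$, consider the maps $i_S(p,Q)=(\partial_pS,p)$ and $o_S(p,Q)=(Q,\partial_QS)$ into $N$. Define an operator $\mathcal T[S]$ from forms to currents by
$$
\int_N\mathcal T[S]u\wedge u'=\int_{U\times U}\chi_1\,e^{-s(S-p\cdot\partial_pS)}\,i_S^*u\wedge o_S^*u'.\tag{4.3}
$$
It describes a branch of the return map with generating function $S$. The case $S=0$ corresponds to an infinitely long branch. Our model operator is
$$K(s)=\partial_\epsilon\mathcal T[\epsilon H]\big|_{\epsilon=0}.$$

To compute it, put $V_B=\nabla B(p)\cdot\partial_q$ and $V_A=\nabla A(q)\cdot\partial_p$. Let $[W^u]=\delta_0(p)\,dp_1\wedge\dots\wedge dp_n$, and define
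$$
\omega_0=A(q)[W^u],\quad \omega_1=-\iota_{V_A}[W^u],\quad \ell_0(u)=\int_{W^s}Bu,\quad\ell_1(u)=\int_{W^s}\iota_{V_B}u .
$$
Since $\iota_{V_A}\Omega=dA$ and $\iota_{V_B}\Omega=-dB$, we have
$$
d_s\omega_0=\Omega\wedge\omega_1,\qquad \ell_1(\Omega\wedge u)=\ell_0(d_su).\tag{4.4}
$$

By Cartan's formula,
$$\partial_\epsilon i_{\epsilon H}^*u\big|_{\epsilon=0}=A\,i_0^*\mathcal L_{V_B}u+dA\wedge i_0^*\iota_{V_B}u,$$
and similarly for $o_{\epsilon H}$ with $A$ and $B$ interchanged. Pullbacks by $i_0$ involve only $dp$, and pullbacks by $o_0$ involve only $dQ$. Differentiating (4.3) therefore gives
$$
Ku=\begin{cases}
\ell_0(d_su)\,\omega_1,&k=n-1,\\
\big(\ell_1(d_su)-s\,\ell_0(u)\big)\,\omega_0+\ell_0(u)\,d_s\omega_1,&k=n,\\
\ell_1(u)\,d_s\omega_0,&k=n+1,
\end{cases}\tag{4.5}
$$
and $K=0$ in all other degrees.

The entry of $K$ from $\xi$ to $\eta$ is
$$O\big(\langle\xi,\eta\rangle\,\langle\xi_p,\eta_q\rangle^{-\infty}\big).\tag{4.6}$$
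By (4.2), $K:\mathcal H_{\rm in}\to\mathcal H_{\rm out}$ is bounded for large $m$.

Fix a unit vector $\mathbf e$ in the fiber, real if $\mathbb K=\mathbb R$. Let $\Pi\in\mathcal R$ be the orthogonal projection onto it. Define the meromorphic functions
$$
G_0(s)=\big\langle\ell_0(\mathcal G\,\omega_0\mathbf e),\mathbf e\big\rangle,\qquad G_1(s)=\big\langle\ell_1(d_s\mathcal G\,\omega_0\mathbf e),\mathbf e\big\rangle .
$$
Their Laurent coefficients at zero, like those of $Y$ and $Z$, lie in $\mathbb K$.

**Lemma 4.2.** *For $\mu\in\mathbb C$, let $D_k=\det(I-\mu\,\mathcal G\,\Pi K)$ on $k$-forms. Then*
$$
D_{n\pm1}=1-\mu G_1,\qquad D_n=(1-\mu G_1)(1-\mu G_1+s\mu G_0),
$$
*and $D_k=1$ for all other $k$.*

*Proof.* We omit $\mathbf e$ from the notation. By continuation from $\operatorname{Re}s\gg1$, the operator $\mathcal G$ commutes with $d_s$ and $\Omega\wedge$ in the region where $\chi=1$. Thus (4.4) gives
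$$\ell_0(d_s\mathcal G\omega_1)=\ell_1(\mathcal Gd_s\omega_0)=G_1 .$$
This settles the degrees $n\pm1$.

In degree $n$, apply the functionals $\ell_1d_s-s\ell_0$ and $\ell_0$ to the vectors $\mathcal G\omega_0$ and $\mathcal Gd_s\omega_1$. The diagonal entries of the resulting matrix are $G_1-sG_0$ and $G_1$. The matrix is triangular, because
$$(\ell_1d_s-s\ell_0)(\mathcal Gd_s\omega_1)=s\,\ell_1(\Omega\wedge\mathcal G\omega_1)-s\,\ell_0(d_s\mathcal G\omega_1)=0.\qquad∎$$

### 4.3. The nonvanishing property

**Lemma 4.3.** *Let $E(s)$ be meromorphic near 0. For every ball $U$ as above, one can choose $A,B$ so that $G_0\not\equiv0$ and the coefficient of $s^0$ in the Laurent expansion of $G_1+EG_0$ is nonzero.*

*Proof.* Fix $B$ with $B(0)=1$ and $\nabla B(0)\neq0$. Then $V_B(z)$ is a nonzero vector in $E_u(z)$.

For large $t$, choose a function $\tilde A_t$ on the strong unstable manifold of $\varphi_t(z)$, supported in a ball of small fixed radius around $\varphi_t(z)$. We take $\tilde A_t$ bounded in $C^\infty$ uniformly in $t$, with value 1 at the center and derivative 1 in the direction of $d\varphi_tV_B(z)$. Put $A=\tilde A_t\circ\varphi_t$. For large $t$ we then have
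$$A\in C_c^\infty(U),\qquad A(0)=1,\qquad\nabla A(0)\cdot\nabla B(0)\ge ce^{\theta t}.$$

Substitute into (4.1) the identity
$$R(s)=\int_0^te^{-su}\varphi_{-u}^*\,du+e^{-st}R(s)\varphi_{-t}^* .$$
Up to time $t$, the support of $I_-\omega_0$ stays close to the orbit of $z$, so it does not return to the flow box. Hence
$$\mathcal G\,\omega_0\mathbf e=\omega_0\mathbf e+e^{-st}\chi I_+R(s)\varphi_{-t}^*I_-\omega_0\mathbf e .$$

The current $\varphi_{-t}^*I_-\omega_0\mathbf e$ is integration over a local weak unstable manifold, against a compactly supported section bounded in $C^\infty$. These manifolds are uniformly smooth and their conormal bundles lie in $E_u^*$. So the current is bounded in $\mathcal H^m$, uniformly in $t$.

Choose $\epsilon\in(0,\theta)$ so that $R$ and $E$ have no poles in $0<|s|\le\epsilon$. On the circle $|s|=\epsilon$ we get
$$G_0=1+O(|e^{-st}|),\qquad G_1=\nabla A(0)\cdot\nabla B(0)+O(|e^{-st}|).$$
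For large $t$, it follows that $G_0(\epsilon)\ne0$ and that the mean of $G_1+EG_0$ over the circle is nonzero. ∎

### 4.4. Proof of Theorem 1

We use the following result, proved in §5.

**Theorem 2.** *Let $U$ be small enough and let $A,B\in C_c^\infty(U)$ be real. Let $\mathscr M$ be a compact set of polynomials in $\mathbb K[s]$ of bounded degree, with $1-\mu G_1\not\equiv0$ for all $\mu\in\mathscr M$. Let $d\in\mathbb N$.*

*Then for large $T$ there are continuous maps $\mathscr M\ni\mu\mapsto f_{T,\mu}\in C^\infty(M;\mathbb R)$ such that, as $T\to\infty$ and uniformly in $\mu$:*

1. *$f_{T,\mu}\to1$ in $C^r$;*
2. *the Laurent coefficients at 0 of degree at most $d$ of $Y_{f_{T,\mu}\alpha}$ and $Z_{f_{T,\mu}\alpha}$ converge to those of $Y_\alpha(1-\mu G_1)$ and $Z_\alpha(1-\mu G_1+s\mu G_0)$, respectively.*

*Proof of Theorem 1.* 1. Let $\mathscr U$ be the set of forms $f\alpha$ with $f$ smooth and $\|f-1\|_{C^r}<\varepsilon$. In the $C^2$ topology, $h$ is continuous and $\lambda$ is upper semicontinuous. So after decreasing $\varepsilon$, all forms in $\mathscr U$ are Anosov and satisfy (1.1).

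For $\alpha'\in\mathscr U$ put $\Phi_{\alpha'}=Z_{\alpha'}-FY_{\alpha'}$, so that
$$\zeta_{\alpha',\rho}-F=\Phi_{\alpha'}/Y_{\alpha'}.\tag{4.7}$$
We may assume that no $\Phi_{\alpha'}$ vanishes identically, since otherwise we are done. By Lemma 2.1, the order of $\Phi_{\alpha'}$ at zero is bounded below on $\mathscr U$. Let $\nu$ be its minimum, attained at $\alpha_0$.

From now on we apply the constructions of §§3–4 to $\alpha_0$, and write $Y,Z,\Phi$ for its functions. The forms $f_{T,\mu}\alpha_0$ lie in $\mathscr U$ for large $T$.

2. Choose $A,B$ by Lemma 4.3 with $E=-sZ/\Phi$, and put $\Theta=G_1+EG_0$. By Theorem 2, the Laurent coefficients of $\Phi_{f_{T,\mu}\alpha_0}$ up to any prescribed degree converge to those of
$$Z(1-\mu G_1+s\mu G_0)-FY(1-\mu G_1)=\Phi\,(1-\mu\Theta).$$
Apply this to a constant $\mu\neq0$ with $1-\mu G_1\not\equiv0$. By minimality of $\nu$, the limit has order at least $\nu$. Hence $\Theta$ is holomorphic at zero, and Lemma 4.3 gives $\Theta(0)\neq0$. Moreover
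$$1-G_1/\Theta=EG_0/\Theta\not\equiv0 .$$
Let $\nu'$ be the order at zero of $Y(1-G_1/\Theta)$.

3. Fix a large integer $D$. For $a\in\mathbb K[s]$ of degree less than $D$, let $\mu_a\in\mathbb K[s]$ be the polynomial of degree less than $D$ such that
$$\Phi\,(1-\mu_a\Theta)=s^\nu\big(a(s)+O(s^D)\big).$$
Then $\mu_0=1/\Theta+O(s^D)$. So $Y(1-\mu_0G_1)$ has order $\nu'$ once $D$ is large.

Apply Theorem 2 to the polynomials $\mu_a$, with $a$ in a small closed ball of $\mathbb K^D$ centered at 0. Put $\alpha_{T,a}=f_{T,\mu_a}\alpha_0$. Consider the map sending $a$ to the coefficients of $s^\nu,\dots,s^{\nu+D-1}$ in $\Phi_{\alpha_{T,a}}$. It is continuous and converges uniformly to the identity. By Brouwer's theorem it has a zero $a_T$ for large $T$, and $a_T\to0$.

Let $\alpha'=\alpha_{T,a_T}$. The coefficients of $\Phi_{\alpha'}$ of degree less than $\nu$ vanish by minimality, so $\Phi_{\alpha'}=O(s^{\nu+D})$. For large $T$, the coefficient of $s^{\nu'}$ in $Y_{\alpha'}$ is nonzero. By (4.7),
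$$\zeta_{\alpha',\rho}-F=O(s^{\nu+D-\nu'}).$$
Since $\nu$ and $\nu'$ do not depend on $D$, this proves the smooth statement.

4. Suppose $M$ is real analytic. Apply the heat semigroup of an analytic metric to the functions $\alpha_{T,a}/\alpha$, for a time that is sufficiently small depending on $T$. The resulting functions are analytic. By the continuity noted in §2.2, the convergence used in step 3 persists, and the same argument applies. ∎

## 5. Perturbation along long branches

In this section we prove Theorem 2. Fix a large integer $J$, to be chosen at the end.

We write $\delta=e^{-cT}$, where $c>0$ is small and independent of $J$. For functions of $(p,Q)$, the notation $O(\cdot)$ means a bound in every $C^l$ norm, uniform in $T$, in $\mu$ and in the branch.

### 5.1. The branches

Take $\mathcal V$ from Lemma 3.2. Take a set $\mathcal W$ of $\lceil e^{h_1T}\rceil$ excursions with distinct orbits from Lemma 3.1. Make the orbit of $z$ into an excursion $v_0$. Fix $\kappa>0$ with
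$$r\lambda_1(1+7\kappa)<2h_1,\tag{5.1}$$
and let $T_1=\kappa T+O(1)$ be a multiple of $\tau_0$.

For an excursion $v$, let $\hat v$ be its restriction to $[-T_1,t_v+T_1]$. Both ends of $\hat v$ are within $Ce^{-\theta T_1}$ of $\gamma_0(0)$.

For $b=(w,v)\in\mathcal W\times\mathcal V$, form a pseudo-orbit from $z$ to $z$. It consists, in order, of the part of $\hat v_0$ after $z$, then $\hat v$, then $\hat w$, and then the part of $\hat v_0$ before $z$. Its length and holonomy are
$$
\tau_b=t_{v_0}+t_v+t_w+6T_1\in[\kappa T,(1+7\kappa)T],\qquad\rho_b=\sigma_w\rho_v\sigma,
$$
where $\sigma_w,\sigma\in\rho(\pi_1(M))$ do not depend on $v$.

**Lemma 5.1.** *Let $U$ be small, independently of $J$, and let $T$ be large. For each $b$ there is a smooth family of orbit segments $\Gamma_b(p,Q)$, $(p,Q)\in U\times U$, called a branch, with the following properties.*

1. *The segment $\Gamma_b(p,Q)$ starts at a point $(q,p)\in N$. It first returns to $N$ at a point $(Q,P)$, after time $\tau$ and with holonomy $\rho_b$. There is a function $S_b=O(\delta)$ such that*
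$$q=\partial_pS_b,\qquad P=\partial_QS_b,\qquad\tau=\tau_b+S_b-p\cdot\partial_pS_b.\tag{5.2}$$
2. *Along any subsegment of duration $t$, we have $\|d\varphi_t^{\pm1}\|\le Ce^{\lambda_1t}$.*
3. *The interiors of all these segments are pairwise disjoint.*

*Proof.* 1. Place transversals $N_j$ of uniform size along the pseudo-orbit, at time intervals between 1 and 2, the first and last being $N$. We seek points $x_j\in N_j$ related by the Poincaré maps. We prescribe the $p$-coordinate of the first point to be $p$, and the $q$-coordinate of the last point to be $Q$.

The linearized problem has an inverse bounded in the supremum norm, uniformly in $b$ and $T$. Indeed, one solves forward for the stable components and backward for the unstable ones, and the jumps are small perturbations. The implicit function theorem gives a locally unique solution on a fixed ball, with
$$x_j(p,Q)=O(1).\tag{5.3}$$
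It stays within $C(|p|+|Q|+e^{-\theta T_1})$ of the pseudo-orbit. Away from its ends, the pseudo-orbit keeps a fixed distance from $N$. So for small $U$ the segments are first returns.

Each segment follows the orbit of $z$ for time $T_1-C$ at both ends. By hyperbolicity, $q$ and $P$ are exponentially small in $T$. Interpolating with (5.3) gives $q,P=O(\delta)$.

Put $S_b=\tau-\tau_b+p\cdot q$. Since $d\tau=P\cdot dQ-p\cdot dq$, we have $dS_b=P\cdot dQ+q\cdot dp$. Also $|S_b(0,0)|\le CTe^{-\theta T_1}$. This proves part 1.

2. Apart from boundedly many intervals of bounded length, the segments lie in the neighborhood of $\Lambda$ from Lemma 3.1. This gives part 2.

3. Distinct first return segments have disjoint interiors. If the branches $b=(w,v)$ and $b'=(w',v')$ share a segment, then they coincide, by local uniqueness.

In that case $\Gamma_b(0,0)$ shadows both pseudo-orbits. After a bounded time shift, $w$ and $w'$ are therefore $o(1)$-close on their common window. By (3.1) they remain close outside it, so $w=w'$ by expansivity. Comparing lengths and holonomies gives $t_v=t_{v'}$ and $\rho_v=\rho_{v'}$ for large $T$. Hence $v=v'$. ∎

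### 5.2. The perturbed form

Let $\mu\in\mathscr M$. By Lemma 3.2, for each $w\in\mathcal W$ there are unique real numbers $\epsilon_b$, indexed by $b=(w,v)$, such that
$$\sum_{v\in\mathcal V}\epsilon_b\,e^{-s\tau_b}\rho_b=|\mathcal W|^{-1}\mu(s)\Pi\pmod{s^J}.$$
To see this, cancel $\sigma_w$, $\sigma$ and the factor $e^{-s(\tau_b-t_v)}$, none of which depends on $v$. The numbers $\epsilon_b$ are real linear in $\mu$, and
$$|\epsilon_b|\le CT^Je^{-h_1T}.\tag{5.4}$$
Taylor's formula, applied after the same cancellation, gives
$$
\mu_T(s):=\sum_b\epsilon_be^{-s\tau_b}\rho_b=\mu(s)\Pi+O\big((T|s|)^J\big),\qquad|s|\le T^{-1}.\tag{5.5}
$$

On each branch choose a transversal $N_j$ within bounded time of the midpoint, and let $t$ be the flow time from it. Then $(t,p,Q)$ are coordinates on the tube swept out by the branch. Fix $\chi_0\in C_c^\infty((0,1))$ with integral 1. Define $f=f_{T,\mu}$ by
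$$f=1+\epsilon_b\,\chi_0(t)H(p,Q)\quad\text{on the tube of }b,\qquad f=1\quad\text{elsewhere}.$$

**Lemma 5.2.** *We have $f\to1$ in $C^r$. The return maps and return times of $f\alpha$ and $\alpha$ agree off the branches. On the branch $b$, those of $f\alpha$ are given by (5.2) with $S_b$ replaced by*
$$\tilde S_b=S_b+\epsilon_b\big(H+O(\delta)\big),$$
*and $\tilde S_b=S_b$ outside $\operatorname{supp}H$.*

*Proof.* By the chain rule and part 2 of Lemma 5.1, the functions $p,Q$ have $C^r$ norm at most $T^Ce^{r\lambda_1\tau_b/2}$ in the middle of the tube. The tubes are disjoint. So (5.1) and (5.4) give $f\to1$ in $C^r$.

For $0<t<1$ write $\alpha=dt+\alpha_b$, where $\alpha_b=O(1)$ by (5.3). The Reeb field of $f\alpha$ is proportional to $(1-\alpha_b(V))\partial_t+V$, where $V$ is tangent to the $(p,Q)$ variables and
$$\iota_Vd\alpha_b=d_{p,Q}\log f-(\partial_t\log f)\,\alpha_b .$$

The inverse of $d\alpha_b$ is the matrix of Poisson brackets of the coordinates $(p,Q)$. Its nonzero entries are the entries $\pm\partial Q_i/\partial q_j$ of the differential of the unperturbed return map. Write that differential as a product along the branch. By (5.3) and part 2 of Lemma 5.1, its $l$-th derivatives in $(p,Q)$ are bounded by $C_lT^le^{\lambda_1\tau_b}$. Since $r\geq2$, (5.1) and (5.4) now give $V=O(\delta)$.

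The field $V$ vanishes outside $\operatorname{supp}H$. So the perturbed segments stay in the tube, and they are again parametrized by their boundary values $(p,Q)\in U\times U$. Their generating function $\tilde S_b$ is defined as in Lemma 5.1.

Reeb orbits are critical points of the action. Hence, at fixed $(p,Q)$,
$$\partial_{\epsilon_b}\tilde S_b=\int\chi_0H\,\alpha=H(p,Q)+O(\delta),$$
where the integral is over the perturbed segment. Integrating in $\epsilon_b$ finishes the proof. ∎

### 5.3. The operator estimate

Let $\widetilde{\mathcal T}$ be the return operator of $f\alpha$, and put $\Delta=\widetilde{\mathcal T}-\mathcal T$. The flow preserves an orientation of $E_u$, so the maps $i_{S_b}$ and $i_{\tilde S_b}$ preserve orientation. Therefore
$$
\Delta=\chi\Delta\chi=\sum_be^{-s\tau_b}\rho_b\big(\mathcal T[\tilde S_b]-\mathcal T[S_b]\big).
$$

**Lemma 5.3.** *For large $m$ we have $\Delta=\mu_TK+\Delta'+\Delta''$ as operators $\mathcal H_{\rm in}\to\mathcal H_{\rm out}$. Here $\Delta'$ is an entire family of bounded operators, and $\Delta''$ is an entire family of trace class operators. The entry of $\Delta'$ from $\xi$ to $\eta$ vanishes unless $g_{\rm out}(\eta)\le\delta^{1/16}g_{\rm in}(\xi)$. For bounded $s$ with $\operatorname{Re}s\ge-1/T$,*
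$$\|\Delta'\|+\|\Delta''\|_{\rm tr}\le C\delta^{1/4}.$$

*Proof.* For such $s$ the factors $e^{-s\tau_b}$ are bounded. By (4.3), the entries of $\mathcal T[S]$ have the form
$$
\int e^{i(\xi_p\cdot p-\eta_q\cdot Q)}\,a[S]\,dp\,dQ,\qquad a[S]=\chi_1\,e^{i(\xi_q\cdot\partial_pS-\eta_p\cdot\partial_QS)}\,e^{-s(S-p\cdot\partial_pS)}\,\mathsf m(\partial^2S),
$$
where $\mathsf m$ is a matrix of polynomials. In orthonormal bases of $\mathcal H_{\rm in}$ and $\mathcal H_{\rm out}$, the entries are multiplied by $(g_{\rm out}(\eta)/g_{\rm in}(\xi))^m$. The sum of the absolute values of these weighted entries bounds the trace norm.

Put $\Xi=\max([\xi],[\eta])$. We divide the entries into three regions.

1. *The region $\Xi\le\delta^{-1/4}$.* We have $|\epsilon_b|\le\delta$ and $\delta\Xi\le1$. Taylor's formula and Lemma 5.2 give
$$a[\tilde S_b]-a[S_b]-\epsilon_b\,\partial_\epsilon a[\epsilon H]\big|_{\epsilon=0}=O(|\epsilon_b|\delta\,\Xi^2)=O(|\epsilon_b|\delta^{1/2}).$$
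Integrate by parts and sum over $b$, using $\sum_b|\epsilon_b|\le CT^J$. The entries of $\Delta-\mu_TK$ in this region are then bounded by $C_lT^J\delta^{1/2}\langle\xi_p,\eta_q\rangle^{-l}$ for every $l$. By (4.2), their weighted sum is at most $CT^J\delta^{1/2}$ when $m>2n$.

By (4.2) and (4.6), the weighted sum of the entries of $\mu_TK$ outside this region obeys the same bound for large $m$. We put both groups of terms into $\Delta''$. Only entries of $\Delta$ remain.

2. *The region $\Xi>\delta^{-1/4}$, $g_{\rm out}(\eta)>\delta^{1/16}g_{\rm in}(\xi)$.* We claim that here
$$|\xi_p|+|\eta_q|\ge\delta^{1/8}\Xi\ge\Xi^{1/2}.$$
Suppose the first inequality fails and $[\xi]=\Xi$. Then $\xi\in\mathcal C_s$, so $g_{\rm in}(\xi)=\Xi$. But (4.2) gives $g_{\rm out}(\eta)\le C\delta^{1/8}\Xi$, a contradiction. The case $[\eta]=\Xi$ is symmetric.

For $S=S_b$ and $S=\tilde S_b$, the phase $\xi_q\cdot\partial_pS-\eta_p\cdot\partial_QS$ is $O(\delta\Xi)$. So the full phase is nonstationary, and the entries of $\mathcal T[S]$ are $O(\Xi^{-\infty})$. Their weighted sum over this region and over all $b$ is $O(\delta^\infty)$. We put these entries into $\Delta''$ too.

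3. *The region $\Xi>\delta^{-1/4}$, $g_{\rm out}(\eta)\le\delta^{1/16}g_{\rm in}(\xi)$.* These entries define $\Delta'$. The region is a union of products of level sets of the two dyadic weights.

The return maps preserve volume and have first derivatives bounded by $e^{CT}$. Hence each block has $L^2$ norm at most $\|\Delta\|_{L^2\to L^2}\le e^{CT}$, with $C$ independent of $m$. Schur's test for the blocks gives
$$\|\Delta'\|\le 2e^{CT}\delta^{m/16}.$$
This is at most $\delta$ for large $m$.

For fixed $T$ the same estimates hold locally uniformly in $s\in\mathbb C$, with different constants. So both families are entire. ∎

### 5.4. Determinants and end of the proof

Let $\tilde\zeta_k$ be the functions of §2.2 for the form $f\alpha$.

**Lemma 5.4.** *There is a constant $C_1$, independent of $J$, such that*
$$\frac{\tilde\zeta_k(s)}{\zeta_k(s)}=\det\big(I-\mu(s)\,\mathcal G\,\Pi K\big)+O(T^{C_1-J}),\qquad T^{-2}\le|s|\le2T^{-2}.$$

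*Proof.* 1. Any product of the operators $\mathcal T$ and $\widetilde{\mathcal T}$ has the form $u\mapsto(\Psi^{-1})^*(e^{-s\tau}\varrho\,u)$. Define its flat trace by
$$\operatorname{tr}^\flat=\sum_{\Psi(x)=x}\frac{e^{-s\tau}\operatorname{tr}\varrho\,\operatorname{tr}(\wedge^kd\Psi^{-1})}{|\det(I-d\Psi^{-1})|},$$
and extend the definition linearly. It is invariant under cyclic permutations of the factors.

The fixed points are closed trajectories of vector fields that switch between the two Reeb fields at integer times. The two fields are $C^1$-close, so they have common invariant cones. Also, return times to the small transversal $N$ are large. Hence $d\Psi-I$ is uniformly invertible. For each switching pattern, the fixed points with $\tau\le t$ are then $e^{-Ct}$-separated in $N\times\mathbb R$, so their total number is at most $Ce^{Ct}$.

Consequently the following series converge absolutely for $\operatorname{Re}s>s_1$, with $s_1>0$ independent of $T$. Closed orbits missing $N$ are unaffected by the perturbation, so
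$$
\log\frac{\tilde\zeta_k}{\zeta_k}=-\sum_{j\ge1}\frac1j\operatorname{tr}^\flat\big(\widetilde{\mathcal T}^j-\mathcal T^j\big)=-\sum_{j\ge1}\frac1j\operatorname{tr}^\flat(\mathcal G\Delta)^j.\tag{5.6}
$$
The second equality is the cyclic expansion of $\log(I-\mathcal T-\Delta)-\log(I-\mathcal T)$.

2. For a smooth, compactly supported piece of one of these operators, the diagonal entries decay rapidly, because $d\Psi-I$ is invertible. By Poisson summation, their sum is the flat trace. For fixed $j,T$ and sufficiently large $\operatorname{Re}s$ we may sum over the pieces, since their number and derivatives grow at most exponentially in $\tau$. So $\operatorname{tr}^\flat(\mathcal G\Delta)^j$ is the sum of the diagonal entries of $(\mathcal G\Delta)^j$.

Put $\mathcal N=\mathcal G'\Delta'$. By Lemmas 4.1 and 5.3, $\mathcal G\Delta-\mathcal N$ is of trace class on $\mathcal H_{\rm in}$. For large $T$ we have $C_0\delta^{1/16}<1$, so $\mathcal N$ strictly decreases the weight $g_{\rm in}$. Hence all powers of $\mathcal N$ have zero diagonal, and
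$$\operatorname{tr}^\flat(\mathcal G\Delta)^j=\operatorname{tr}\big((\mathcal G\Delta)^j-\mathcal N^j\big).$$
Increase $s_1$ so that $\mathcal G$ has no poles in $\operatorname{Re}s\ge s_1$. By analyticity, this identity holds throughout $\operatorname{Re}s>s_1$.

Near the point $s_1+\frac12$, the function $\mu_T$ is exponentially small in $T$, so $\|\mathcal G\Delta\|+\|\mathcal N\|<\frac12$. There (5.6) becomes the Fredholm determinant identity
$$
\tilde\zeta_k/\zeta_k=\det\big(I-(I-\mathcal N)^{-1}(\mathcal G\Delta-\mathcal N)\big).\tag{5.7}
$$

3. Consider the rectangle
$$-1/T<\operatorname{Re}s<s_1+1,\qquad|\operatorname{Im}s|<\epsilon_0 .$$
Take $\epsilon_0$ so small that, for large $T$, all poles of $\mathcal G$ in its closure lie in $[0,s_1]$. Remove the closed discs of radius $T^{-2}/2$ around these poles. The remaining domain is connected. On it,
$$\|\mathcal G\|+\|\mathcal G''\|_{\rm tr}\le CT^{C_2},$$
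with $C_2$ independent of $J$. By Lemma 5.3, $\mathcal N$ is exponentially small there, so (5.7) holds on the whole domain.

On the annulus $T^{-2}\le|s|\le2T^{-2}$, Lemma 5.3 and (5.5) give
$$(I-\mathcal N)^{-1}(\mathcal G\Delta-\mathcal N)=\mu\,\mathcal G\,\Pi K+\mathcal B,\qquad\|\mathcal B\|_{\rm tr}\le CT^{C_2-J}.$$
The operator $\mathcal A=\mu\,\mathcal G\,\Pi K$ has rank at most 2. The lemma now follows from the standard estimate
$$|\det(I-\mathcal A-\mathcal B)-\det(I-\mathcal A)|\le C(1+\|\mathcal A\|)^2\|\mathcal B\|_{\rm tr},\qquad\|\mathcal B\|_{\rm tr}\le1.\qquad∎$$

*Proof of Theorem 2.* Continuity in $\mu$ is clear from the construction, and part 1 is contained in Lemma 5.2.

After multiplication by a fixed power of $s$, the functions $1-\mu G_1$, $\mu\in\mathscr M$, form a compact family of holomorphic functions near 0, none identically zero. So they have boundedly many zeros in a fixed small disc. Near 0 they are bounded below by a constant times the product of the distances to these zeros. Thus for each $\mu$ and large $T$, the annulus of Lemma 5.4 contains a circle centered at 0 on which
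$$|1-\mu G_1|\ge T^{-C_3},$$
with $C_3$ independent of $J$.

On this circle, Lemmas 4.2 and 5.4 give
$$
Y_{f\alpha}=Y_\alpha(1-\mu G_1)+O(T^{C_4-J}),\qquad Z_{f\alpha}=Z_\alpha(1-\mu G_1+s\mu G_0)+O(T^{C_4-J}),
$$
with $C_4$ independent of $J$. By Lemma 2.1, none of these functions has a pole inside the circle other than at 0. Cauchy's formula shows that their Laurent coefficients of degree at most $d$ differ by $O(T^{C_4+2d-J})$. Choosing $J>C_4+2d$ proves part 2. ∎
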